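\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defprop}[theorem]{Definition/Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\St}{\mathfrak S}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Real summation and o-minimal trajectories]{Real summation of formal solutions and\\ o-minimal trajectories of analytic vector fields}
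\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Formal power series solutions of real analytic differential equations are multisummable, but their sums need not be real when the real axis is a singular direction. We construct a real sum for all of them, with no hypothesis on levels, resonances or singular directions. It commutes with derivation, analytic functions and composition. As in the theory of summability with respect to a germ of Mozo-Fern\'andez and Sch\"afke, the essential point is invariance under changes of the germ, ramifications and blow-ups. We deduce that a single polynomially bounded o-minimal structure contains, for every real analytic vector field in any dimension, trajectories asymptotic to each formal invariant curve not contained in the singular locus.
\end{abstract}

\maketitle

\section{Introduction}

Divergent power series $\hat y$ arise as formal solutions of analytic systems
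\begin{equation}\label{ode}
t^p\,y'=A(t,y),\qquad A\in\C\{t,y\}^n,\quad p\geq1,
\end{equation}
and each of them is the asymptotic expansion of true solutions on small sectors \cite{RS1}. Summation selects one of these solutions: by a theorem of B.~Braaksma \cite{Br}, also proved by J.-P.~Ramis and Y.~Sibuya \cite{RS2}, $\hat y$ is multisummable outside finitely many singular directions.

If $A$ and $\hat y$ are real, one would like a real solution for $t>0$ whose geometry is tame. A strong form of tameness is that its graph be definable in an o-minimal expansion of the real field. In geometric terms, a real analytic vector field $\xi$ and a formal curve $\Gamma\neq0$ are given, with
\begin{equation}\label{inv}
\xi(\Gamma(t))=h(t)\,\Gamma'(t),\qquad \Gamma\in(t\R[[t]])^n,\quad h\in\R((t))\setminus\{0\},
\end{equation}
and one looks for an o-minimal trajectory asymptotic to $\Gamma$.

Several cases are known. L.~van den Dries and P.~Speissegger \cite{DS} proved that the sums of series multisummable in the positive direction lie in one o-minimal structure. This requires that direction to be nonsingular. J.-P.~Rolin, F.~Sanz and R.~Sch\"afke \cite{RSS} proved that each solution asymptotic to $\hat y$ is o-minimal under conditions on the eigenvalues of the linear part and on the Stokes phenomenon. They also showed that the resulting structures can be pairwise incompatible, and that a non-oscillating trajectory in $\R^5$ need not be o-minimal. O.~Le Gal, Sanz and Speissegger \cite{LSS} treated interlaced pencils in dimension three. For arbitrary $\xi$ and $\Gamma$, Le Gal and Sanz \cite{LS} found an asymptotic trajectory that does not oscillate with respect to subanalytic sets. On the algebraic side, J.~van der Hoeven \cite{vdH} embedded the differentially algebraic transseries in a Hardy field, without compatibility with composition.

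These results lead to two questions. Does every curve \eqref{inv} have an o-minimal asymptotic trajectory? Can such trajectories be chosen for all $\xi$ and $\Gamma$ in the same structure? As far as we know, both have remained open. We answer both affirmatively:

\begin{quote}\em
There is a polynomially bounded, model complete, o-minimal expansion of $\R_{\mathrm{an}}$ in which every real formal solution of a real system \eqref{ode} is the expansion of a unique definable germ of solution, and every curve \eqref{inv} has definable asymptotic trajectories.
\end{quote}

The method has a parallel in the work of J.~Mozo-Fern\'andez and Sch\"afke \cite{MS}. They write a series in several variables as a series in one germ $P$ with convergent coefficients, and they control sums by families of functions with exponentially small differences. Their notions are therefore unaffected by multiplying $P$ by a unit, and pass through ramifications and blow-ups. We construct a real summation with the same invariance. We then show that a germ obtained from such sums by composition, implicit functions and division again has a single divergent variable after finitely many blow-ups along a suitable formal arc. This yields quasianalyticity, and the monomialization theory of Rolin, Speissegger and A.~Wilkie \cite{RSW} yields o-minimality.

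Several ideas are borrowed. Proceeding level by level with quotient sheaves is due to B.~Malgrange and Ramis \cite{MR}; see also \cite{RS2}. Obtaining a real sum from half of the Stokes automorphism is J.~\'Ecalle's median summation. Real summation compatible with composition is part of his program of analyzable functions \cite{Ec,EM}, and O.~Costin \cite{Co} carried out a real summation for nonresonant systems of rank one. We do not use results from resurgence theory. The reduction of quasianalyticity to arcs follows \cite{RSS,LR}.

Section 2 fixes the notation and collects the tools. In Section 3 we construct lateral sums at one level, starting from arbitrary data at the lower levels (Proposition \ref{lateral}). The real sum is defined in Section 4 by means of Theorem \ref{levels}, which is proved in Section 5. Section 6 treats ramification, composition (Theorem \ref{realsum}) and blow-ups (Theorem \ref{regular}). The main results, Theorems \ref{omin} and \ref{traj}, are in Section 7, and Section 8 gives two examples.

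\section{Preliminaries}

\subsection{Notation}
For a tuple $f$ of power series in $t$, let $j^Nf$ be its Taylor polynomial of degree $N$. Its \emph{tail} $f^{[N]}$ is defined by $f=j^Nf+t^Nf^{[N]}$, so that $f^{[N]}(0)=0$.

Directions $\theta=\arg t\in\R$ are taken on the Riemann surface of the logarithm. We use the following sheaves on $\R$. Their germs at $\theta$ are holomorphic functions on a small sector around $\theta$.
\begin{itemize}
\item $\cM$: functions that are $O(|t|^{-N})$ for some $N$ (\emph{moderate} functions);
\item $\cA$: functions with an asymptotic expansion in $\C((t))$;
\item $\cE^{k}$, $k>0$: functions that are $O(\exp(-C|t|^{-k}))$ for some $C>0$;
\item $\cE^{k+}$, $k>0$: functions that satisfy this bound for every $C$.
\end{itemize}
We write $\cE^{0+}$ for the sheaf of \emph{flat} functions, those with expansion $0$. Put $J_0=\R$ and $J_k=(-\frac\pi{2k},\frac\pi{2k})$. Conjugation acts on series through their coefficients, and on functions by $w\mapsto\overline{w(\bar t)}$.

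\subsection{The indicator}
Let $w$ be a section of $(\cM/\cE^{k+})^n$ over an open interval. Its indicator
\[h_w(\theta)=\limsup_{r\to0}\,r^k\log|w(re^{i\theta})|\in[-\infty,0]\]
does not depend on the local representatives. We use the Phragm\'en--Lindel\"of theorem on the indicator \cite[\S5.7]{Ti}, whose conclusions are local in $\theta$. If $w\ne0$, then $h_w$ is finite and \emph{trigonometrically convex}, that is, $\rho e^{ik\theta}\mapsto\rho h_w(\theta)$ is locally convex. Moreover, $w=O(\exp(-C|t|^{-k}))$ on a sector around $\theta$ whenever $C<-h_w(\theta)$.

\begin{lemma}\label{watson}
\begin{enumerate}
\item If $w$ is defined over $J_k$, then $h_w(\theta)=-\ord(w)\cos k\theta$ for a number $\ord(w)\in[0,\infty]$.
\item Let $I$ be an open interval containing $J_k$ and one of its endpoints. No trigonometrically convex function is negative throughout $I$. Hence every section of $\cE^k/\cE^{k+}$ over $I$ is zero.
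\end{enumerate}
\end{lemma}

\begin{proof}
If $h\le0$ is trigonometrically convex on $J_k$, then $h(\theta)/\cos k\theta$ is a convex function of $\tan k\theta\in\R$ that is bounded above. It is therefore constant. In particular $h$ tends to $0$ at the endpoints of $J_k$, which gives (2).
\end{proof}

Thus $\ord(w)$ can be computed on any single ray of $J_k$.

\subsection{Formal solutions}
A linear system $w'=\hat Bw$ over $\C((t))$ has a formal fundamental matrix $\hat F\,t^Ge^{Q}$ \cite[Chapter 3]{PS}. Here $\hat F\in GL_n(\C((t^{1/\nu})))$ for some $\nu$, the matrix $Q$ is diagonal with entries $q_j\in t^{-1/\nu}\C[t^{-1/\nu}]$, and $G$ is constant and commutes with $Q$. We call the $q_j$ the \emph{exponents}, and $\deg q_j$ is the degree in $1/t$. The exponents of a block triangular system are those of its diagonal blocks. If all $q_j$ lie in $\C[t^{-1}]$, one can take $\nu=1$, and $\hat B$ is called \emph{unramified}.

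A \emph{pair} consists of a system \eqref{ode} and a formal solution $\hat y\in(t\C[[t]])^n$. Its exponents are those of $\hat B=t^{-p}\partial_yA(t,\hat y)$. Every pair becomes unramified after a substitution $t=s^\nu$. The product of two unramified pairs is unramified. So is the pair satisfied by a tail $\hat y^{[N]}$ of an unramified pair.

Let $\cK\subset\C((t))$ be the set of all $t^{-m}\Phi(t,\hat y)$, where $m\in\N$, $\Phi\in\C\{t,y\}$ and $\hat y$ comes from an unramified pair. Let $\cL=\cK[t^\alpha\ (\alpha\in\C),\log t]$ be the corresponding ring of formal expressions.

\begin{lemma}\label{field}
\begin{enumerate}
\item If $f=t^{-m}\Phi(t,\hat y)$ is a power series, then $f=\Psi(t,\hat y^{[m]})$ with $\Psi$ convergent. The set $\cK$ is a differential field, stable under conjugation and under substitution of elements of $\cK\cap t\C[[t]]$ in convergent series.
\item If $M$ and $b$ have entries in $\cK$ and $M$ is unramified, then every solution of $w'=Mw+b$ in $\C((t))^n$ has entries in $\cK$. In particular, this holds for the matrix $\hat F$ of an unramified pair.
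\item For $q\in t^{-1}\C[t^{-1}]$, every element of $e^q\cL$ has a primitive in $e^q\cL$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The convergent series $\Phi(t,j^m\hat y+t^my)$ is divisible by $t^m$. The other assertions follow by taking products of pairs and using \eqref{ode}.

(2) After multiplication by a power of $t$, we have $w(0)=0$. Adjoin the equation for $w$ to a pair in terms of which $M$ and $b$ are written. The new linearization is block triangular, hence unramified. The matrix $\hat F$ solves
\begin{equation}\label{gauge}
F'=\hat BF-F(G/t+Q'),
\end{equation}
which has the exponents $q_i-q_j$.

(3) The equation $w'+q'w=g$ has a solution in $\C((t))[t^\alpha,\log t]$, by recursion if $q\ne0$ and by termwise integration if $q=0$. The coefficients of the monomials $t^\alpha\log^jt$ in $w$ satisfy a triangular system to which (2) applies.
\end{proof}

\subsection{Quasianalytic classes}
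We use the results of \cite[Sections 3 and 5]{RSW} in the following form.

\begin{theorem}\label{rsw}
For $n\in\N$, let $\cC_n$ be an algebra of smooth real germs at $0\in\R^n$ containing the analytic germs. Assume that
\begin{enumerate}
\item the family is stable under composition, implicit functions, and division by $x_i$ of germs vanishing on $x_i=0$;
\item every germ in $\cC_n$ has a representative \emph{of class $\cC$}, that is, one whose germ at each point belongs to $\cC_n$ after translation;
\item the Taylor map $\cC_n\to\R[[x]]$ is injective.
\end{enumerate}
Let $\R_\cC$ be the expansion of the real field by the restrictions to compact boxes of functions of class $\cC$ near these boxes. Then $\R_\cC$ is o-minimal, model complete and polynomially bounded. If $X$ is definable and $0\in\overline X\setminus X$, there is $g\in\cC_1^n$ with $g(0)=0$ and $g(t)\in X$ for small $t>0$.
\end{theorem}

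Stability under derivation, also required in \cite{RSW}, follows from (1) by taking difference quotients.

\section{Sectorial solutions and lateral sums}

\subsection{Solutions on small sectors}
The first lemma is a form of the classical existence theorem; compare \cite{RS1}. We prove the version that we need.

\begin{lemma}\label{flat}
Let $H(t,w)$ be holomorphic and $O(|t|^{-p})$ for $t$ in a sector around $\theta$ and $|w|<r$. Assume that $H(t,0)$ is flat and that $\partial_wH(t,0)$ has an unramified asymptotic expansion. Then $w'=H(t,w)$ has a flat solution on a sector around $\theta$.
\end{lemma}

\begin{proof}
We may assume $\theta=0$. Choose $F_0\sim\hat F$ by the Borel--Ritt theorem and put $w=F_0u$. Then $u'=(Q'+G/t)u+R(t,u)$, where $R(t,0)$ and $\partial_uR(t,0)$ are flat. For some $m$, we have $\partial_u^2R=O(|t|^{-m})$ when $|u|\le|t|^m$. We solve
\begin{equation}\label{integral}
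u(t)=t^G\int^te^{Q(t)-Q(s)}s^{-G}R(s,u(s))\,ds
\end{equation}
for $t=e^{-\alpha-i\beta}$ in the domain $|\beta|\le\delta\min(1,\alpha-\alpha_0)$.

For a component with exponent $q$ and leading coefficient $a$, the path in the $(\alpha,\beta)$-plane is chosen as follows.
\begin{itemize}
\item If $q=0$ or $\re a>0$, it comes horizontally from $\alpha=+\infty$.
\item If $\re a<0$, it starts at $(\alpha_0,0)$, follows the boundary, and ends horizontally.
\item If $q\ne0$ and $\re a=0$, it comes from $\alpha=+\infty$ along the side of the boundary on which $\re q\to+\infty$, and ends vertically.
\end{itemize}
For $q\neq0$ of degree $l$, the derivative of $\re q$ in the direction of angle $\phi$ is $l|a|e^{l\alpha}(\cos(\arg a+l\beta+\phi)+o(1))$. For small $\delta$ and large $\alpha_0$, it is at most $-ce^\alpha$ along the path, with $c>0$.

Let $t^{\pm G}=O(|t|^{-g})$. It follows that, for every $L>g$, the linear integral operator in \eqref{integral} maps $O(|t|^L)$ to $O(|t|^{L-2g})$, with a bound independent of $\alpha_0$. Fix $L>m+2g$. For large $\alpha_0$, the right hand side of \eqref{integral} is a contraction of the ball $|u|\le|t|^L$. For the fixed point, a bound with exponent $L$ implies one with exponent $2L-m-2g$. Hence $u$ is flat.
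\end{proof}

\begin{lemma}\label{linear}
Let $B$ have entries in $\cA_\theta$ and expansion $\hat B$, and let $w\ne0$ be a flat solution of $w'=Bw$. Up to moderate factors in both directions, $|w|$ is the maximum of $|e^q|$ over some nonzero exponents $q$ of $\hat B$. Their leading terms have negative real part in the direction $\theta$.
\end{lemma}

\begin{proof}
After a ramification, $\hat B$ is unramified. Apply Lemma \ref{flat} to \eqref{gauge}, with $B$ in place of $\hat B$ and with the unknown $F-F_0$. This gives a fundamental matrix $Ft^Ge^Q$ with $F\sim\hat F$. So $w=Ft^Ge^Q\kappa$ with $\kappa$ constant. If $\kappa_j\ne0$, then $e^{q_j}$ is flat on an open sector around $\theta$, which forces the stated sign.
\end{proof}

For the rest of this section, fix an unramified pair. A \emph{local solution} is a solution of \eqref{ode} in some $\cA_\theta^n$ with expansion $\hat y$. Local solutions exist at every $\theta$, by the Borel--Ritt theorem and Lemma \ref{flat}.

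For an integer $k\ge1$, let $Z_k$ be the finite set of $c\in\C^*$ such that $-ct^{-k}$ is the leading term of an exponent. Put $C_k=\max(\{0\}\cup\{|c|:c\in Z_k\})$. The difference $w$ of two local solutions solves a linear system with expansion $\hat B$, so Lemma \ref{linear} gives:
\begin{enumerate}
\item[(a)] $w\in\cE^1$.
\item[(b)] If $w\in\cE^k$, then either $w\in\cE^{k+1}$ or $h_w(\theta)=-\re(ce^{-ik\theta})$ for some $c\in Z_k$. The first case holds if $h_w(\theta)<-C_k$.
\item[(c)] If $w\in\cE^k$ and $k>\max_j\deg q_j$, then $w=0$.
\end{enumerate}

\begin{definition}
For $k\in\N$, a \emph{$k$-solution} on an open interval is a section of $(\cA/\cE^{k+1})^n$ that is represented near each point by a local solution. It \emph{lifts} a $(k-1)$-solution if the two agree modulo $\cE^k$.
\end{definition}

By (a), there is exactly one $0$-solution on $\R$. By (b), a $k$-solution is determined by its class modulo $\cE^{k+}$.

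\begin{lemma}\label{correct}
Let $k\geq1$, and let $\varphi$ be a section of $(\cA/\cE^{k+})^n$ over $I$ with expansion $\hat y$. Assume that its error $r=t^p\varphi'-A(t,\varphi)$ satisfies $h_r<-C_k$ on $I$. Then there is a unique $k$-solution $y$ on $I$ with $h_{y-\varphi}<-C_k$, and it satisfies $h_{y-\varphi}\le h_r$.
\end{lemma}

\begin{proof}
Let $\theta\in I$ and $C_k<C<-h_r(\theta)$. Substitute $y=\varphi+\exp(-Ce^{ik\theta}t^{-k})w$ in \eqref{ode}, using a local representative of $\varphi$. Lemma \ref{flat} applies to the equation for $w$. By (b), the local solutions obtained for the various $\theta$ and $C$ agree modulo $\cE^{k+1}$. Uniqueness also follows from (b).
\end{proof}

\subsection{Lateral sums}
In the next statement, $\sigma$ need not come from a multisum. This is what allows us to modify the sum at one level and then go on to the next.

\begin{proposition}\label{lateral}
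Let $k\ge1$ and let $\sigma$ be a $(k-1)$-solution on $J_{k-1}$. Then $\sigma$ lifts to a $k$-solution $y^+$ on an open interval containing $(-\frac\pi{2k},\frac\pi{2k}]$, and to a $k$-solution $y^-$ on an open interval containing $[-\frac\pi{2k},\frac\pi{2k})$.
\end{proposition}

\begin{proof}
By conjugation, it suffices to construct $y^+$. Choose $\delta>0$ so small that $\frac\pi{2k}+\delta\in J_{k-1}$ and that no function $\re(ce^{-ik\theta})$, $c\in Z_k$, vanishes on $(-\frac\pi{2k},-\frac\pi{2k}+\delta)$. Let $0<d<\delta/2$. Then $ce^{-ikd}\notin\R$ for $c\in Z_k$. Put $z=e^{ikd}t^{-k}$, so that $d+J_k$ corresponds to $\re z>0$.

We first replace $\sigma$ by a single function. Cover the closure of $d+J_k$ by a finite chain of small intervals carrying local solutions $y_i$ that represent $\sigma$. On the overlaps, $y_{i+1}-y_i=O(e^{-2\rho|z|})$ for some $\rho>0$. An exponentially small cocycle is the coboundary of bounded holomorphic functions, given by Cauchy--Heine integrals (see \cite[Theorem 3.5]{MS}). So for any $N$ there are bounded $b_i$ with $b_{i+1}-b_i=z^Ne^{\rho z}(y_{i+1}-y_i)$. The functions
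\[\varphi=y_i-z^{-N}e^{-\rho z}b_i\]
glue. For $\re z\ge0$ and large $|z|$, the difference $\varphi-y_i$ and its $z$-derivative are $O(|z|^{-N}e^{-\rho\re z})$.

Next, put $y=\varphi+t^LF_0u$, where $F_0$ is a truncation of $\hat F$. Take $L$ large, and then take $N$ and the order of truncation large. On the half-plane, \eqref{ode} becomes
\[tu'=tQ'u+R_0(t,u)+r_0(t).\]
Here $R_0(t,0)=0$, the function $R_0$ is bounded for $|u|\le1$, and $r_0=O(|z|^{-2}e^{-\rho\re z})$. Let $D=d/dz$. Divide the $j$-th equation by $-kz$ if $\deg q_j\le k$, and by $tq_j'$ otherwise. We get
\begin{equation}\label{half}
\mathsf Lu=R(z,u)+\varepsilon(z)Du+r(z).
\end{equation}
The operator $\mathsf L$ is diagonal. Its entries are $D$, $D+ce^{-ikd}$ with $c\in Z_k$, or $1$, according as $\deg q_j$ is less than, equal to, or greater than $k$. We have $R(z,0)=0$. Both $R$ and $\varepsilon$ tend to $0$ as $z\to\infty$, uniformly for $|u|\le1$, and $r$ satisfies the same bound as $r_0$.

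We solve \eqref{half} up to an error $e^{-\Lambda z}$, for any given $\Lambda>\rho$. Let $H^2$ be the Hardy space of $\re z>x_0$. By the Paley--Wiener theorem, it consists of the functions
\[u(z)=\int_0^\infty e^{-\lambda(z-x_0)}\check u(\lambda)\,d\lambda,\qquad \|u\|=\|\check u\|_{L^2}<\infty.\]
The subspace $e^{-az}H^2$ corresponds to $\operatorname{supp}\check u\subset[a,\infty)$ and is stable under multiplication by bounded holomorphic functions. Let $V$ correspond to $\operatorname{supp}\check u\subset[\rho,\Lambda]$, and let $\pi_V$ be the orthogonal projection on $V$. On $V$, the operator $D$ multiplies $\check u$ by $-\lambda$. Hence $D$ and $\mathsf L^{-1}$ are bounded on $V^n$ independently of $x_0$, and $\sup|u|\le\sqrt\Lambda\,\|u\|$ there.

As $x_0\to\infty$, the quantities $\|r\|$, $\sup|\varepsilon|$ and $\sup_{|u|\le1/2}|\partial_uR|$ tend to $0$. For large $x_0$, the map
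\[u\mapsto\mathsf L^{-1}\pi_V\bigl(R(z,u)+\varepsilon Du+r\bigr)\]
is therefore a contraction of a small ball of $V^n$. The argument of $\pi_V$ lies in $e^{-\rho z}H^2$. So the fixed point $u$ satisfies \eqref{half} modulo $e^{-\Lambda z}H^2$.

The function $\varphi+t^LF_0u$ thus represents $\sigma$ on $d+J_k$, and its error has indicator at most $-\Lambda\cos k(\theta-d)$. For large $\Lambda$, Lemma \ref{correct} gives a lift of $\sigma$ on $I_d=(-\frac\pi{2k}+2d,\frac\pi{2k}+\frac d2)$.

It remains to glue these lifts. Suppose that two of them differ on $I_d\cap I_{d'}=(a,b)$. The indicator of the difference is finite, negative and continuous. By (b), it equals a single function $-\re(ce^{-ik\theta})$ just to the right of $a$. By the choice of $\delta$, this formula extends it to a negative trigonometrically convex function on $(-\frac\pi{2k},b)$. As $b>\frac\pi{2k}$, this contradicts Lemma \ref{watson}.
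\end{proof}

\section{Summation in the real direction}

\begin{theorem}\label{levels}
For each $k\in\N$ there is a map $\Sigma_k$ from $\cK$ to the sections of $\cA/\cE^{k+1}$ over $J_k$ that commutes with conjugation and has the following properties for every unramified pair.
\begin{enumerate}
\item $y_k=\Sigma_k\hat y$ is a $k$-solution on $J_k$, which lifts $y_{k-1}$ if $k\ge1$.
\item $\Sigma_k(t^{-m}\Phi(t,\hat y))=t^{-m}\Phi(t,y_k)$ for $m\in\N$ and $\Phi\in\C\{t,y\}$.
\end{enumerate}
\end{theorem}

The proof occupies Section \ref{proof}, and $\Sigma_k$ always denotes the map constructed there.

\begin{defprop}\label{sum}
For an unramified pair and large $k$, the section $y_k$ is represented by a true solution $y$ over $J_k$, whose germ along $t>0$ does not depend on $k$. The formula
\[\Sigma\bigl(t^{-m}\Phi(t,\hat y)\bigr)=t^{-m}\Phi(t,y)\]
defines a morphism of differential $\C$-algebras on $\cK$. It commutes with conjugation and with substitution in convergent series, and $\Sigma f\sim f$.
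\end{defprop}

\begin{proof}
The first assertion follows from (c). If $\Phi(t,\hat y)=0$, then $\Phi(t,y)$ is a true function that is exponentially small of order $k+1$ over $J_k$. The length of $J_k$ exceeds $\pi/(k+1)$, so the function vanishes by Watson's lemma. Applied to products of pairs, this shows that $\Sigma$ is well defined. The other properties follow from the formula and Lemma \ref{field}(1).
\end{proof}

\section{Proof of Theorem \ref{levels}}\label{proof}

A \emph{relation} of a pair is a series $\Phi\in\C\{t,y\}$ with $\Phi(t,\hat y)=0$. We first show that it suffices to preserve relations modulo $\cE^{k+}$.

\begin{lemma}\label{relations}
Let $k\in\N$ and let $y$ be a $k$-solution on $J_k$. If $\Phi(t,y)\in\cE^{k+}$ for all relations $\Phi$, then $\Phi(t,y)\in\cE^{k+1}$ for all relations $\Phi$.
\end{lemma}

\begin{proof}
The relations form an ideal that is stable under $t^p\partial_t+A\cdot\partial_y$. Let $\Phi_1,\dots,\Phi_l$ generate it. For each local representative of $y$, the vector $w=(\Phi_i(t,y))_i$ solves a linear system $t^pw'=M(t,y)w$. The expansion of this system does not depend on the representative.

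Suppose that $w\in\cE^{a+}$ throughout $J_k$, with $k\le a<k+1$. Let $b$ be the least degree greater than $a$ of an exponent of that system. By Lemma \ref{linear}, $w\in\cE^b$, and $w=0$ if there is no such degree. If $b\ge k+1$, we are done. Otherwise $w$ defines a section of $(\cE^b/\cE^{b+})^l$ over $J_k\supset\overline{J_b}$, so $w\in\cE^{b+}$ by Lemma \ref{watson}. Start with $a=k$ and repeat this step finitely many times.
\end{proof}

For $k=0$, take the unique $0$-solution of each pair. By Lemma \ref{relations}, applied to products of pairs, formula (2) of the theorem defines $\Sigma_0$. From now on, let $k\ge1$ and assume that $\Sigma_{k-1}$ has been constructed.

\subsection{Lateral sums of transseries}
Let $y^\pm$ be the lifts of $y_{k-1}$ given by Proposition \ref{lateral}. For $f=t^{-m}\Phi(t,\hat y)$, put $\Sigma^\pm f=t^{-m}\Phi(t,y^\pm)$ modulo $\cE^{k+}$. By Lemma \ref{watson}(2), this is the only lift of $\Sigma_{k-1}f$ over $J_k$ that extends past $\pm\frac\pi{2k}$. So it depends only on $f$. The maps $\Sigma^\pm$ are differential morphisms, they commute with convergent series, and conjugation exchanges them.

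Let $\cB$ be the ring of sections of $\cM/\cE^{k+}$ over $J_k$. It is filtered by $\ord$, which is superadditive on products and is not decreased by derivation. Let $\hat\cB\supset\cB$ be its completion. Both $\Sigma^\pm f$ lift $\Sigma_{k-1}f$, so
\begin{equation}\label{positive}
\ord(\Sigma^+f-\Sigma^-f)>0\qquad(f\in\cK).
\end{equation}

Let $\cP$ be the additive semigroup of all $q\in t^{-1}\C[t^{-1}]$ whose leading term is $-c(q)t^{-k}$ with $c(q)$ real and positive. Let $\T$ be the differential ring of formal sums
\[T=f_0+\sum_{q\in\cP}e^qf_q,\qquad f_0\in\cK,\quad f_q\in\cL,\]
that have, for each $C$, only finitely many nonzero terms with $c(q)\le C$. Put $c(0)=0$ and $\ord(T)=\min\{c(q):f_q\ne0\}$. Then $\T$ is complete. For a tuple $T$ whose $f_0$ is a power series vanishing at $0$, define $\Phi(t,T)$ by Taylor expansion at $f_0$.

Extend $\Sigma^\pm$ to finite sums in $\T$ by sending each monomial $e^qt^\alpha\log^jt$ to the corresponding function. Then
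\begin{equation}\label{isometry}
\ord(\Sigma^\pm T)=\ord(T).
\end{equation}
Indeed, on all but finitely many rays of $J_k$, one of the exponentials $e^q$ in $T$ dominates the others by more than any power of $t$, and $c(q)=\ord(T)$ for it. Its coefficient has the nonzero expansion $f_q$, so it is not flat on that ray.

Therefore $\Sigma^\pm$ extend to isometric differential morphisms $\T\to\hat\cB$ with closed images. By Taylor's formula, they commute with convergent series.

\subsection{The Stokes automorphism}

\begin{lemma}\label{scalar}
Let $q\in t^{-1}\C[t^{-1}]$, $0<C<\infty$ and $w\in\cB$. Assume $\ord(w)>0$ and $\ord(w'-q'w)\ge C$. If $q\notin\cP$, then $\ord(w)\ge C$. If $q\in\cP$, then $\ord(w-\kappa e^q)\ge C$ for some $\kappa\in\C$.
\end{lemma}

\begin{proof}
By Lemma \ref{watson}(1), it suffices to obtain the estimate on one ray. Put $g=w'-q'w$.

Let $q\notin\cP$. If $\deg q\geq k$, choose a ray of $J_k$ on which the leading term of $q$ has positive real part. If $\deg q<k$ or $q=0$, choose any ray. In both cases $we^{-q}\to0$ on the ray. Hence $w=\int_0^te^{q(t)-q(s)}g(s)\,ds$, which gives the estimate.

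Let $q\in\cP$ and use the ray $t>0$. If $c(q)<C$, then $w$ differs from the same integral by some $\kappa e^q$. If $c(q)\ge C$, integrate from a fixed $t_0>0$ instead, and take $\kappa=0$.
\end{proof}

\begin{lemma}\label{image}
$\Sigma^+(\T)=\Sigma^-(\T)$.
\end{lemma}

\begin{proof}
By symmetry, it suffices to show that $y^-\in\Sigma^+(\T)^n$ for every unramified pair. Choose a real $\epsilon$ with $0<\epsilon\le\ord(y^--y^+)$. We construct finite sums $T_j$ such that $r_j=y^--\Sigma^+T_j$ has order at least $j\epsilon$, starting with $T_1=\hat y$.

Given $T_j$, we have $\ord(T_j-\hat y)\ge\epsilon$ by \eqref{isometry}. The element $W=t^{-p}A(t,T_j)-T_j'$ has positive order, and Taylor's formula gives
\[r_j'\equiv(\Sigma^+\hat B)\,r_j+\Sigma^+W\]
modulo terms of order at least $(j+1)\epsilon$. By Lemma \ref{field} and variation of constants, there is a finite sum $U$ of positive order with $U'\equiv\hat BU+W$ to the same precision. Then
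\[w=t^{-G}(\Sigma^+\hat F)^{-1}(r_j-\Sigma^+U)\]
has positive order and satisfies $w'\equiv Q'w$. By Lemma \ref{scalar}, $w\equiv e^Q\kappa$, where $\kappa_i=0$ unless $q_i\in\cP$. Put $T_{j+1}=T_j+U+\hat Ft^Ge^Q\kappa$. Since the image of $\Sigma^+$ is closed, the lemma follows.
\end{proof}

We can now define the automorphism $\St=(\Sigma^+)^{-1}\Sigma^-$ of $\T$. It is isometric, commutes with derivation and convergent series, and fixes the monomials $e^qt^\alpha\log^jt$. Conjugation transforms it into $\St^{-1}$. By \eqref{positive},
\begin{equation}\label{unipotent}
\ord(\St T-T)>\ord(T)\qquad(T\ne0).
\end{equation}
The gain in \eqref{unipotent} is not uniform in $T$, so the next statement needs a proof.

\begin{lemma}\label{nilpotent}
For $f\in\cK$, we have $\ord((\St-1)^jf)\to\infty$ as $j\to\infty$.
\end{lemma}

\begin{proof}
Write $f=t^{-m}\Phi(t,\hat y)$. Let $\Pi$ be the monoid generated by those exponents of the pair that lie in $\cP$. We claim that every solution $T=\hat y+\sum e^qf_q$ of \eqref{ode} in $\T^n$ is supported in $\Pi$.

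Otherwise, take $q\notin\Pi$ with $f_q\ne0$ and $c(q)$ minimal. The terms of the equation that are nonlinear in $T-\hat y$ do not contribute to the coefficient of $e^q$. So $e^qf_q$ solves $w'=\hat Bw$. Hence $q$ is an exponent, a contradiction.

The claim applies to all $\St^j\hat y$. Thus all $\St^jf$, and all $(\St-1)^jf$, are supported in $\Pi$. The set $c(\Pi)$ has only finitely many elements below any bound, and we conclude by \eqref{unipotent}.
\end{proof}

\subsection{End of the proof}
For $f\in\cK$ and $s\in\R$, put
\[\St^sf=\sum_{j\ge0}\binom sj(\St-1)^jf.\]
Modulo any given order, this is a polynomial in $s$. The identities
\[\St^s\bigl(t^{-m}\Phi(t,\hat y)\bigr)=t^{-m}\Phi(t,\St^s\hat y),\qquad(\St^sf)'=\St^s(f'),\qquad\St(\St^sf)=\St^{s+1}f\]
hold for $s\in\N$, and therefore for all $s$. The last one shows that the notation is consistent for negative integers $s$. The same argument then gives $\overline{\St^sf}=\St^{-s}\bar f$.

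Define $\mu=\Sigma^+\St^{1/2}:\cK\to\hat\cB$. It commutes with conjugation, because
\[\overline{\mu f}=\Sigma^-\St^{-1/2}\bar f=\Sigma^+\St^{1/2}\bar f.\]

For an unramified pair, $\St^{1/2}\hat y$ solves \eqref{ode}. Let $\varphi_C$ be the image under $\Sigma^+$ of its terms of order less than $C$. Then $\varphi_C\equiv y_{k-1}$ modulo $\cE^k$, and the error of $\varphi_C$ has order at least $C$. On a relatively compact subinterval of $J_k$ and for large $C$, Lemma \ref{correct} gives a $k$-solution $y_k$ with $h_{y_k-\varphi_C}\le-C\cos k\theta$. By uniqueness, it depends neither on $C$ nor on the subinterval. We obtain a $k$-solution $y_k$ on $J_k$ that lifts $y_{k-1}$ and whose class in $\hat\cB^n$ is $\mu\hat y$.

Since this class determines $y_k$, the construction respects conjugation and products of pairs. For a relation $\Phi$, the class of $\Phi(t,y_k)$ in $\cB$ is $\mu(0)=0$. By Lemma \ref{relations}, $\Phi(t,y_k)\in\cE^{k+1}$. Hence formula (2) of the theorem defines $\Sigma_k$. \qed

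\section{Behaviour under ramification, composition and blow-ups}

\subsection{Change of the germ}

\begin{proposition}\label{germ}
Let $P=at^e+\cdots\in\R\{t\}$, with $a>0$ and $e\ge1$. For $f\in\cK$, we have $f\circ P\in\cK$ and $\Sigma(f\circ P)=(\Sigma f)\circ P$.
\end{proposition}

\begin{proof}
Substituting $P$ transforms an unramified pair into an unramified pair. It sends $\cE^k$ to $\cE^{ek}$, $\cE^{k+}$ to $\cE^{ek+}$, and sections over $J_k$ to sections over $J_{ek}$. We prove by induction on $j$, for all such pairs, that
\[\Sigma_j(\hat y\circ P)=y_k\circ P\quad\text{as $j$-solutions on $J_j$},\qquad ek\le j<e(k+1).\]
For $j=0$, this is the uniqueness of the $0$-solution.

Let $ek<j<e(k+1)$. Then $y_k\circ P$ is a $j$-solution on $J_{ek}\supset\overline{J_j}$ that lifts $\Sigma_{j-1}(\hat y\circ P)$. Both lateral sums at level $j$ are therefore equal to it. So $\St$ fixes $\hat y\circ P$, and the claim follows.

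Let $j=ek>0$. By the induction hypothesis and uniqueness, $y^\pm\circ P$ are the lateral sums of $\hat y\circ P$ at level $j$. The substitution extends to a continuous morphism between the rings $\T$ of levels $k$ and $j$. Indeed, $e^{q\circ P}$ and $P^\alpha$ are monomials times convergent units, and $\log P-e\log t$ is convergent. This morphism commutes with $\Sigma^+$ and $\Sigma^-$. Hence it commutes with $\St$, and with $\St^{1/2}$ and $\mu$.
\end{proof}

Let $\cD$ be the differential field of real Puiseux series $f$ such that $f(t^\nu)\in\cK$ for some $\nu\ge1$. It contains the components of every real formal solution of a system \eqref{ode}. Define $\Sigma f$ by $(\Sigma f)(t^\nu)=\Sigma(f(t^\nu))$ for $t>0$. By Proposition \ref{germ}, this does not depend on $\nu$.

\begin{theorem}\label{realsum}
The map $\Sigma$ embeds $\cD$ as a differential field in the ring of germs at $0^+$ of real analytic functions. It commutes with substitution in real convergent series, and $\Sigma f\sim f$. If $f,\gamma\in\cD$ and $\gamma=at^e+\cdots$ with $a,e>0$, then
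\[f\circ\gamma\in\cD\qquad\text{and}\qquad\Sigma(f\circ\gamma)=\Sigma f\circ\Sigma\gamma.\]
\end{theorem}

\begin{proof}
In view of Definition/Proposition \ref{sum}, only the last assertion needs a proof. The real and imaginary parts of a formal solution together solve a real system. So $f(t^\nu)=t^{-m}\Phi(t,\hat y)$ with real $\Phi$ and a real unramified pair. By the binomial series, $\gamma^{1/\nu}\in\cD$, and its sum is $(\Sigma\gamma)^{1/\nu}$. After a ramification, we may thus assume that $f=\hat y$ and that $\gamma$ is a power series.

Let $N>pe$ and $P=j^N\gamma$. The equation
\[\frac{dY}{dv}=\frac{t^N}{(P+t^Nv)^p}\,A(P+t^Nv,Y)\]
is analytic in $(t,v,Y)$ at the origin. Let $\Psi(t,v,Y_0)$ be its convergent solution with value $Y_0$ at $v=0$. By uniqueness,
\begin{equation}\label{flow}
y(P+t^Nv)=\Psi(t,v,y(P)),
\end{equation}
both for $y=\hat y$ and for $y=\Sigma\hat y$. Substitute $v=\gamma^{[N]}$ in the first case and $v=\Sigma\gamma^{[N]}$ in the second, and apply Proposition \ref{germ}.
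\end{proof}

\subsection{Blow-ups along a formal arc}
Put $\cD_0=\cD\cap t\R[[t]]$ and $v=(v_1,\dots,v_m)$. Let $\cR_m\subset\R[[t,v]]$ be the ring of all series $\Phi(t,u(t),v)$, where $\Phi$ is real and convergent and $u$ is a tuple in $\cD_0$. These series diverge only through the germ $t$. The ring $\cR_m$ is stable under $\partial_v$ and under substitution in convergent series. It is also stable under exact division by $t$, as one sees by writing $u=t(u'(0)+u^{[1]})$. We have $\cR_0=\R+\cD_0$.

For $\eta\in(t\R[[t]])^m$, let
\[\beta_N(t,v)=(t,\,j^N\eta+t^Nv).\]
This is a chart of a sequence of blow-ups with centres of codimension two. It transforms the arc $(t,\eta)$ into $(t,\eta^{[N]})$. For $g\in\cR_m$, we have
\begin{equation}\label{blow}
g\circ\beta_N=j^N\bigl(g(t,\eta)\bigr)+t^Ng_N,\qquad g_N\in\cR_m,\quad g_N(0)=0.
\end{equation}
Let $\cD\langle\eta\rangle$ be the increasing union over $N$ of the rings $\{g(t,\eta^{[N]}):g\in\cR_m\}$. By \eqref{blow}, it is stable under exact division by $t$, and hence by any of its nonzero elements.

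We call $\eta$ \emph{free} if $g(t,\eta^{[N]})\ne0$ for all $N$ and all nonzero $g\in\cR_m$. The empty tuple is free, and the tails of a free tuple are free.

\begin{lemma}\label{free}
Let $\eta\in(t\R[[t]])^m$ be free.
\begin{enumerate}
\item If $\psi\in t\R[[t]]$ and $(\eta,\psi)$ is not free, then $\psi\in\cD\langle\eta\rangle$.
\item If $\eta'\in\cD\langle\eta\rangle^m$, then $m=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) After passing to tails, $\Delta(t,\eta,\psi)=0$ for some nonzero $\Delta(t,v,w)\in\cR_{m+1}$. Since $\eta$ is free, $\Delta(t,\eta,w)\ne0$. Replacing $\Delta$ by a $w$-derivative, we may assume that $\partial_w\Delta(t,\eta,\psi)$ is nonzero, say of order $a$ in $t$. Expand at $w=j^a\psi$ and divide by $t^{2a}$. We find that $\chi=\psi^{[a]}$ satisfies
\[g_0+g_1\chi+\chi^2\Delta_2(t,\eta,\chi)=0,\qquad\Delta_2\in\cR_{m+1}.\]
Here $g_1=t^{-a}\partial_w\Delta(t,\eta,j^a\psi)$ is a unit. By the equation itself, $g_0=t^{-2a}\Delta(t,\eta,j^a\psi)$ lies in $t\R[[t]]$. Both belong to $\cD\langle\eta\rangle$. By the analytic implicit function theorem, so does $\chi$.

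(2) For some $N$, we have $t^N(\eta^{[N]})'=\Phi(t,u,\eta^{[N]})$ with $u$ in $\cD_0$. For some $\nu$, the tuple $u(s^\nu)$ is a convergent function of $s$ and of the solution $\hat y(s)$ of a pair. Then $(\hat y(s),\eta^{[N]}(s^\nu))$ solves a system \eqref{ode}, so $\eta\in\cD_0^m$. If $m>0$, the element $v_1-\eta_1(t)$ of $\cR_m$ contradicts freeness.
\end{proof}

For a real pair, $\hat y(-t)$ also solves a real system. Define $S\hat y$ by
\[S\hat y(0)=0,\qquad S\hat y(\pm t)=\Sigma\bigl(\hat y(\pm t)\bigr)\quad(t>0).\]
This is a smooth germ with Taylor series $\hat y$. It solves \eqref{ode} and is analytic for $t\ne0$.

\begin{definition}
Let $(\cC_n)_n$ be the smallest family of algebras of smooth germs that contains the analytic germs and the components of all $S\hat y$, and satisfies condition (1) of Theorem \ref{rsw}. The Taylor series of $F\in\cC_n$ is denoted by $\hat F$.
\end{definition}

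\begin{theorem}\label{regular}
Every $F\in\cC_n$ has the following properties.
\begin{enumerate}
\item[(B)] If $\eta\in(t\R[[t]])^m$ is free and $\Gamma\in\cR_m^n$ vanishes at $0$, then $\hat F\circ\Gamma\circ\beta_N\in\cR_m$ for large $N$. In particular, $\hat F\circ\gamma\in\cD$ for $\gamma\in\cD_0^n$.
\item[(S)] $F\circ\Sigma\gamma=\Sigma(\hat F\circ\gamma)$ for all $\gamma\in\cD_0^n$.
\end{enumerate}
\end{theorem}

\begin{proof}
The smooth germs with (B) and (S) form algebras that contain the analytic germs. They are stable under composition, because tails of free tuples are free. Call a germ \emph{good} if it and all its partial derivatives have (B) and (S). By the chain rule, good germs are stable under composition. We check the generators and the two remaining operations.

\emph{Generators.} Property (S) for $S\hat y$ is trivial if $\gamma=0$. Otherwise it is Theorem \ref{realsum}, applied to $\hat y(\pm t)$ and $\pm\gamma$. For (B), we may assume $\Gamma\ne0$. By freeness, $\Gamma(t,\eta)$ has finite order $e$ in $t$. For $N>pe$, formula \eqref{blow} gives $\Gamma\circ\beta_N=P+t^Ng_N$, with $P$ a polynomial of order $e$. The formal identity \eqref{flow} holds for either sign of $P$, so
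\[\hat y\circ\Gamma\circ\beta_N=\Psi(t,g_N,\hat y\circ P)\]
has components in $\cR_m$. By Lemma \ref{field}(1), each derivative of $S\hat y$ is an analytic function of $t$ and of some $S\hat y^{[N]}$. Hence $S\hat y$ is good.

\emph{Division.} Let $F=x_1H$ be good. Then $x_1^{|\alpha|+1}\partial^\alpha H$ is a polynomial in $x_1$ and the derivatives of $F$. If $\Gamma_1\ne0$, then by freeness and \eqref{blow}, $\Gamma_1\circ\beta_N$ is a power of $t$ times a unit for large $N$. This gives (B) for $\partial^\alpha H$. If $\gamma_1\ne0$, then (S) follows because $\Sigma$ is a morphism of fields. If $\Gamma_1=0$ or $\gamma_1=0$, use instead
\[(\alpha_1+1)\,\partial^\alpha H=\partial_1\partial^\alpha F\qquad\text{on }x_1=0.\]

\emph{Implicit functions.} Let $F(x,w)$ be good, with $F(0)=0\ne\partial_wF(0)$. Let $F(x,\phi(x))=0$ and $\phi(0)=0$. Given $\eta$ and $\Gamma$, put $\psi=\hat\phi(\Gamma(t,\eta))$.

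The tuple $(\eta,\psi)$ is not free. Otherwise, by (B), the nonzero series $\hat F(\Gamma(t,v),w)$ would become an element of $\cR_{m+1}$ after blowing up along $(\eta,\psi)$, and it would vanish on a tail of that tuple.

By Lemma \ref{free}(1), $\psi=g(t,\eta^{[N]})$ for some $N$ and $g\in\cR_m$. Apply (B) to $F$, the map $(\Gamma\circ\beta_N,g)$ and the free tuple $\eta^{[N]}$. After further blow-ups, $\hat F(\Gamma\circ\beta_N,g)$ lies in $\cR_m$ and vanishes on a tail of $\eta$. It is therefore zero. Hence $\hat\phi\circ\Gamma\circ\beta_N=g$, which proves (B) for $\phi$.

For $\gamma\in\cD_0^n$, we now know that $\hat\phi\circ\gamma\in\cD_0$. Property (S) for $F$ gives $F(\Sigma\gamma,\Sigma(\hat\phi\circ\gamma))=0$, which proves (S) for $\phi$. Finally, each derivative of $\phi$ is an analytic function of derivatives of $F$ evaluated at $(x,\phi(x))$. So $\phi$ is good.
\end{proof}

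\section{Quasianalyticity and o-minimality}

\begin{theorem}\label{omin}
The Taylor map is injective on every $\cC_n$. The structure $\R_\cC$ is an o-minimal, model complete, polynomially bounded expansion of $\R_{\mathrm{an}}$. Its field of definable germs at $0^+$ is $\Sigma(\cD)$. In particular, for every real pair, the solution $\Sigma\hat y$ is the only definable germ asymptotic to $\hat y$.
\end{theorem}

\begin{proof}
We verify the hypotheses of Theorem \ref{rsw}. Condition (1) holds by definition. Condition (2) holds for the generators, which are analytic away from $0$. It is preserved by the three operations, since each can be performed at the nearby points. At a point with $x_i\ne0$, division by $x_i$ is multiplication by an analytic germ.

Property (S) with $\gamma=\pm t$ shows that a germ in $\cC_1$ with zero Taylor series is zero. Now let $F$ be of class $\cC$ on a ball around $0$, with $\hat F=0$. Its restriction to a diameter is of class $\cC$. The set of points where this restriction is flat is closed and contains $0$. It is also open, by the case $n=1$. So $F$ vanishes on every diameter. This proves (3), and Theorem \ref{rsw} applies.

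Every $f\in\cD$ satisfies $f(t^\nu)=t^{-m}\Phi(t,\hat y)$ for a real pair, so $\Sigma f$ is definable. Conversely, let $h$ be a definable germ at $0^+$. Subtracting a constant or passing to $1/h$, we may assume $h\to0$. Curve selection in the graph gives $h\circ g_1=g_2$, with $g_1,g_2\in\cC_1$ and $g_1>0$ for $t>0$. We can write $g_1=(tu)^e$ with $u\in\cC_1$ and $u(0)>0$, and the germ $tu$ has a compositional inverse in $\cC_1$. Hence $h(t^e)=g(t)$ for $t>0$, with $g\in\cC_1$. By (S), $g=\Sigma\hat g$ for $t>0$, so $h\in\Sigma(\cD)$.
\end{proof}

The last theorem answers the questions of the introduction. It applies to vector fields of class $\cC$ as well as analytic ones, so the construction does not need to be iterated.

\begin{theorem}\label{traj}
\begin{enumerate}
\item Let $\xi$ be a vector field with components in $\cC_n$, and let $\Gamma$ satisfy \eqref{inv} for $\hat\xi$. After a formal change of parameter, $\Gamma\in\cD_0^n$. The two arcs $\Sigma(\Gamma(\pm t))$, for small $t>0$, are trajectories of $\xi$ up to parametrization. They are definable in $\R_\cC$ and asymptotic to the two half-branches of $\Gamma$.
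\item Let $f\in\R[[t]]$ formally solve $F(t,f,f',\dots,f^{(r)})=0$, where $F$ is a nonzero germ of class $\cC$ at $(0,f(0),\dots,f^{(r)}(0))$. Then $f\in\cD$, and $\Sigma f$ solves the equation.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) After permuting the coordinates and changing the parameter, we have $\Gamma_1=\pm t^e$. Let $\eta$ be a maximal free subtuple of $\Gamma$. By Lemma \ref{free}(1), all $\Gamma_j$ lie in $\cD\langle\eta\rangle$. By (B), so do all $\hat\xi_j(\Gamma)$. Since $\hat\xi_1(\Gamma)=h\Gamma_1'\ne0$, we obtain
\[\Gamma_j'=\Gamma_1'\,\hat\xi_j(\Gamma)/\hat\xi_1(\Gamma)\in\cD\langle\eta\rangle.\]
By Lemma \ref{free}(2), $\eta$ is empty. So $\Gamma\in\cD_0^n$ and $h\in\cD$. Now (S) gives $\xi(\Sigma\Gamma)=\Sigma h\cdot(\Sigma\Gamma)'$, and $\Sigma h$ does not vanish for small $t>0$. The same argument applies to $\Gamma(-t)$.

(2) By (B), the tuple $(f^{(j)}-f^{(j)}(0))_{0\le j\le r}$ is not free. Let $\eta$ be its longest free initial segment. The next component lies in $\cD\langle\eta\rangle$ by Lemma \ref{free}(1). Then $\eta$ is empty by Lemma \ref{free}(2), so $f\in\cD$. We conclude by (S).
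\end{proof}

\section{Examples}

\subsection{First example}
The series $\hat y=\sum_{m\ge0}m!\,t^{m+1}$ solves $t^2y'=y-t$. Its lateral sums at level one differ by a multiple of $e^{-1/t}$, which $\St$ fixes. Hence $\Sigma\hat y=\frac12(y^++y^-)$, the principal value of the Laplace integral.

For a real analytic germ $P$ with $P(0)=0$, the series $\sum m!\,P^{m+1}$ is the model of a $P$-summable series in \cite[Section 8]{MS}. The direction $\arg P=0$ is excluded there. The germ $S\hat y\circ P$ is a real sum in that direction.

Such sums can be taken with respect to several germs at once. For real pairs $\hat y_i$ and real analytic germs $P_i$ vanishing at $0$, Theorem \ref{omin} shows that
\[\Phi\bigl(x,S\hat y_1(P_1(x)),\dots,S\hat y_r(P_r(x))\bigr)\]
depends only on its Taylor series, and not on the choice of the convergent series $\Phi$, the germs $P_i$ or the pairs. It satisfies every analytic partial differential equation that this Taylor series satisfies.

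\subsection{Second example}
The following variant of an example in \cite{RSS} shows that a generic choice of trajectory would not do. Consider
\[t^2y'=(1+it)y-t\]
as a real system for the real and imaginary parts of $y$. All its solutions on $t>0$ are asymptotic to the same series $\hat y$, and any two differ by a multiple of $t^ie^{-1/t}$.

The series $(\hat y(t),\hat y(2t))$ solves a real system with four unknowns, whose solutions are $(y_1(t),y_2(2t))$ with $y_1,y_2$ as above. Such a solution defines the function $\re(y_1-y_2)$, which has infinitely many isolated zeros unless $y_1=y_2$. So the o-minimal solutions are confined to a subfamily of codimension two. The sum $\Sigma$ lies in this subfamily because it commutes with $t\mapsto2t$.

\end{document}
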